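\documentclass[12pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defin}[theorem]{Definition}
\newtheorem{ex}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\eps}{\varepsilon}

\title{Distinct and repeated gaps\\ in the sequence $\alpha n^2$ modulo one}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
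\maketitle

\begin{abstract}
We study the lengths of the $N$ arcs into which the points $\alpha n^2$, $1\le n\le N$, cut the circle $\R/\Z$. These points are conjectured to have the same local statistics as independent random points, for which all $N$ lengths are different. We prove that only $o(N)$ different lengths occur whenever $q^2\|q\alpha\|\to\infty$ as $q\to\infty$. If the irrationality exponent of $\alpha$ is less than $3$, we show that all but $o(N)$ of the arcs have a length that occurs $(\log N)^{\log 4-1+o(1)}$ times. This applies to every algebraic irrational and to almost every real number, and the threshold $3$ is optimal. For random $\alpha$ we also find the order of magnitude of the number of different lengths not exceeding a fixed multiple of the mean spacing. The proofs combine mean value estimates for divisor functions on Bohr sets with a lattice point count.
\end{abstract}

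\tableofcontents

\section{Introduction}

Let $\alpha$ be irrational and let $N\ge3$. We consider the points
\begin{align}\label{points}
x_n=\alpha n^2 \bmod 1,\qquad 1\le n\le N.
\end{align}
They cut $\R/\Z$ into $N$ open arcs, which we call \emph{gaps}. Our aim is to understand how many different lengths these gaps have, and how often a given length is repeated. Write $T_\alpha(N)$ for the number of different lengths.

For the linear sequence $\alpha n$ there are at most three lengths. This was conjectured by Steinhaus and proved by S\'os \cite{Sos}, Sur\'anyi \cite{Suranyi} and \'Swierczkowski \cite{Swi}. The quadratic case was taken up by Drobot \cite{Drobot}, who proved that $T_\alpha(N)\to\infty$ for every irrational $\alpha$. (He works on $[0,1]$, which changes the count by at most $2$.) Since an integer has few representations as a difference of two squares, one has in fact
\begin{align}\label{trivial}
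N^{1-o(1)}\le T_\alpha(N)\le N.
\end{align}
Upper bounds for arbitrary subsets of $\{\alpha m\bmod 1: m\le M\}$ were found by V\^aj\^aitu--Zaharescu \cite{VZ} and Balog--Granville--Solymosi \cite{BGS}. Such a subset has at most $2\sqrt{2M}+1$ gap lengths, but for $M=N^2$ this is weaker than \eqref{trivial}.

The points \eqref{points} are usually compared with independent uniform random points. Rudnick--Sarnak \cite{RS} proved that their pair correlation is Poissonian for almost every $\alpha$, and Rudnick--Sarnak--Zaharescu \cite{RSZ} conjectured the same for all local statistics under a Diophantine condition. See also Marklof--Str\"ombergsson \cite{MS} and Heath-Brown \cite{HB}. Independent points have $N$ different gap lengths almost surely. Larcher--Stockinger \cite{LS} showed that Poissonian pair correlation forces the number of lengths to tend to infinity, and Aistleitner--Lachmann--Leonetti--Minelli \cite{ALLM} constructed such sequences for which it does so arbitrarily slowly.

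The closest earlier results concern the \emph{smallest} gap. Differences of squares up to $N^2$ are sparse, as in the multiplication table problem of Erd\H{o}s \cite{Erdos}. Blomer--Bourgain--Radziwi\l\l--Rudnick \cite{BBRR} observed that this affects the smallest gap in the spectrum of a rectangle. The corresponding effect for \eqref{points} and almost every $\alpha$ was studied by Regavim \cite{Reg} and Aistleitner--El-Baz--Munsch \cite{AEM}.

As far as we know, it has remained open whether $T_\alpha(N)$ has order $N$, both for typical $\alpha$ and for specific numbers such as $\sqrt2$. We show that it does not, and we find the multiplicity of a typical gap. The following notation is used in the statements.

\begin{defin}
The \emph{multiplicity} $\nu(I)$ of a gap $I$ is the number of gaps having the same length as $I$. We write $\|x\|$ for the distance from $x$ to $\Z$. The \emph{irrationality exponent} $\mu(\alpha)$ is the supremum of the $\mu$ such that $\|q\alpha\|<q^{1-\mu}$ for infinitely many $q\in\N$. We set
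\begin{align}\label{constants}
\kappa=\log4-1=0.386\ldots,\qquad \delta=1-\frac{1+\log\log2}{\log2}=0.086\ldots
\end{align}
\end{defin}

\begin{theorem}\label{thm-T}
Let $\alpha$ be irrational.
\begin{itemize}
\item[(i)] If $q^2\|q\alpha\|\to\infty$ as $q\to\infty$, then $T_\alpha(N)=o(N)$.
\item[(ii)] If $\mu(\alpha)<3$, then for every $\eps>0$
\begin{align}\label{T-bounds}
\frac{N}{(\log N)^{\kappa+\eps}}\ll_{\alpha,\eps} T_\alpha(N)\ll_\alpha\frac{N}{(\log N)^{1/50}}.
\end{align}
\end{itemize}
On the other hand, there are $\alpha$ with $\mu(\alpha)=3$ and $\limsup_{N\to\infty} T_\alpha(N)/N\ge\frac1{10}$.
\end{theorem}

\begin{ex}
For $\alpha=\sqrt2$ and $N=7$ the points appear in the cyclic order $x_7$, $x_5$, $x_1$, $x_4$, $x_2$, $x_3$, $x_6$. The gaps have lengths $\|m\sqrt2\|$ with $m=24,24,15,12,5,27,13$. The first two agree because $7^2-5^2=5^2-1^2$, and so $T_{\sqrt2}(7)=6$.
\end{ex}

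Our main result says that, for large $N$, almost every gap takes part in many such coincidences, and it gives their number up to a factor $(\log N)^{o(1)}$.

\begin{theorem}\label{thm-mult}
Let $\alpha$ be irrational with $\mu(\alpha)<3$, and let $0<\eps<1$. Then all but $O_{\alpha,\eps}\big(N(\log N)^{-\eps^2/100}\big)$ of the $N$ gaps $I$ satisfy
\begin{align}\label{mult-bounds}
(\log N)^{\kappa-\eps}\le\nu(I)\le(\log N)^{\kappa+\eps}.
\end{align}
\end{theorem}

\begin{remark}
Almost every $\alpha$ has $\mu(\alpha)=2$, and so does every algebraic irrational by Roth's theorem. Since $T_\alpha(N)=\sum_I1/\nu(I)$, the last assertion of Theorem \ref{thm-T} shows that Theorem \ref{thm-mult} also fails for some $\alpha$ with $\mu(\alpha)=3$. There is no conflict with the conjectured exponential law for the gaps, since multiplicities of size $o(N)$ need not create atoms in the limit.
\end{remark}

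When $\alpha$ is random we can say more. For $s>0$, let $T_\alpha(N;s)$ be the number of different gap lengths not exceeding $s/N$, and put
\begin{align}\label{Phi}
\Phi(N)=\frac{N}{(\log N)^{\delta}(\log\log N)^{3/2}}.
\end{align}

\begin{theorem}\label{thm-random}
Let $\alpha$ be uniformly distributed on $[0,1]$, let $s>0$ be fixed, and let $\psi(N)\to\infty$. With probability tending to $1$ as $N\to\infty$, we have
\begin{itemize}
\item[(i)] $\Phi(N)/\psi(N)\le T_\alpha(N;s)\le\psi(N)\,\Phi(N)$;
\item[(ii)] $\Phi(N)/\psi(N)\le T_\alpha(N)\le\psi(N)\,N^{1/3}\Phi(N)^{2/3}$.
\end{itemize}
\end{theorem}

\begin{remark}
Theorems \ref{thm-mult} and \ref{thm-random}(i) have matching upper and lower exponents. We do \emph{not} determine the exact power of $\log N$ in $T_\alpha(N)$ itself. For random $\alpha$ it lies between $2\delta/3$ and $\delta$, and we expect $\delta$ to be correct. The loss comes from gaps much longer than $1/N$. Since $\delta<\kappa$, for random $\alpha$ most of the different lengths come from the few gaps that violate \eqref{mult-bounds}.
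\end{remark}

The paper is organized as follows.
\begin{itemize}
\item In Section \ref{sec-prelim} we attach to each gap an integer $m=ab$ such that the gap has length $\|\alpha m\|$. We also recall the results we need on divisor functions and on lattice points.
\item In Section \ref{sec-bohr} we bound sums of divisor functions over the Bohr set containing these integers. In particular, few of its elements have many prime factors.
\item In Section \ref{sec-thin} we show that, for most gaps, both $a$ and $b$ avoid any given thin set. Each therefore has at least about $\log\log N$ prime factors, and $m$ has twice as many as a typical integer of its size.
\item In Section \ref{sec-main} we combine these two facts. Theorem \ref{thm-uniform} is a version of the upper bounds in Theorem \ref{thm-T} that is uniform in $\alpha$. Theorems \ref{thm-mult} and \ref{thm-random} are proved there as well.
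\item In Section \ref{sec-examples} we find the exceptional $\alpha$ in Theorem \ref{thm-T}.
\end{itemize}

\section{Preliminaries}\label{sec-prelim}

Throughout, $N$ is large and
\[
\ell=\log N,\qquad L=\log\log N.
\]
In an upper bound, $\ell^{o(1)}$ denotes a quantity that is $O_\eta(\ell^\eta)$ for every $\eta>0$, uniformly in $\alpha$, and similarly for $N^{o(1)}$. As usual, $\tau(n)$ is the number of divisors of $n$, $\omega(n)$ is the number of distinct prime factors, and $\varphi$ is Euler's function. We use the divisor bound $\tau(n)\ll_\eta n^\eta$ freely.

\subsection{Gaps and Their Labels}\label{sec-labels}

A gap with endpoints $x_n$ and $x_{n'}$ has \emph{factors} $a=|n-n'|$ and $b=n+n'$, and \emph{label}
\[
m=ab=|n^2-n'^2|.
\]
Thus $1\le a,b\le2N$ and $m\le N^2$. Let $K$ be a parameter with $1\le K\le\ell$. We call a gap \emph{short} if its length is at most $K/N$, and \emph{long} otherwise. The lengths add up to $1$, so
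\begin{align}\label{long}
\#\{\text{long gaps}\}\le N/K.
\end{align}
A short gap is determined by its factors, and its length is $\|\alpha m\|$. As $\alpha$ is irrational, two short gaps have the same length if and only if they have the same label.

By Dirichlet's theorem we may fix coprime integers $u,q$ with
\begin{align}\label{dirichlet}
1\le q\le N^{3/2},\qquad \theta:=q\alpha-u,\qquad 0<|\theta|<N^{-3/2},
\end{align}
and we put
\begin{align}\label{D}
D=q^2|\theta|=q^2\|q\alpha\|.
\end{align}
For $m\in\N$, let $c(m)$ be the integer nearest to $\alpha m$, and let $r(m)=um-qc(m)$. Then
\begin{align}\label{r-identity}
\alpha m-c(m)=\frac{r(m)+\theta m}{q}.
\end{align}
We say that $m$ is \emph{resonant} if $r(m)=0$. A gap is resonant if its label is.

\begin{lemma}\label{lem-resonant}
The short resonant gaps have at most $N(K/D)^{1/3}$ different labels. If $\mu(\alpha)<3$, then $D\gg_\alpha N^{\eta}$ for some $\eta=\eta(\alpha)>0$, and there are $O_\alpha(N^{1-\eta/4})$ short resonant gaps.
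\end{lemma}

\begin{proof}
A resonant label has the form $m=qk$, and then $\|\alpha m\|=k|\theta|$ by \eqref{r-identity}. Hence
\[
k\le\min\Big(\frac{N^2}{q},\frac{K}{N|\theta|}\Big)\le\Big(\frac{N^2}{q}\Big)^{2/3}\Big(\frac{K}{N|\theta|}\Big)^{1/3}=N\Big(\frac KD\Big)^{1/3}.
\]
If $\mu(\alpha)<3$, then $|\theta|\gg_\alpha q^{-\sigma}$ for some $\sigma=\sigma(\alpha)\in[1,2)$. By \eqref{dirichlet} we get $q\gg_\alpha N^{3/4}$, and so $D\gg_\alpha q^{2-\sigma}\gg_\alpha N^{\eta}$ with $\eta=\frac34(2-\sigma)$. Finally, at most $\tau(m)$ short gaps have label $m$.
\end{proof}

\subsection{Divisor Functions}

Let $\F$ be the class of functions $F:\N\to[0,\infty)$ such that $F(1)=1$ and
\begin{align}\label{class}
F(dn)\le\tau(d)^2F(n)\qquad\text{for all }d,n\in\N.
\end{align}
We need the following extension of Shiu's theorem \cite{Shiu} to functions that are not multiplicative.

\begin{theorem}[Nair--Tenenbaum \cite{NT}]\label{thm-NT}
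Let $F\in\F$, $x\ge2$, $k\in\N$ and $\gcd(v,k)=1$. If $J\subset[0,x]$ is an interval of length $y\ge kx^{1/10}$, then
\[
\sum_{\substack{n\in J\cap\N\\ n\equiv v\ (\mathrm{mod}\ k)}}F(n)\ll\frac{y}{\varphi(k)\log x}\sum_{n\le x}\frac{F(n)}{n},
\]
with an absolute implied constant.
\end{theorem}

This is Theorem 1 of \cite{NT} for the polynomial $kX+v$, $1\le v\le k$. To put it in the form above, bound the terms with $X\le x^{1/20}$ by the divisor bound, and cover the remaining range by intervals $(z,z+w]$ with $x^{1/40}\le w\le z$.

Hooley's function is
\[
\Delta(n)=\max_{w\in\R}\#\{d\mid n:\ e^w<d\le e^{w+1}\}.
\]
For $H\ge2$, the number of divisors of $n$ in any interval $[A,HA]$ is $O(\Delta(n)\log H)$. In particular $\tau(n)\ll\Delta(n)\log 2n$.

\begin{theorem}[Hall--Tenenbaum \cite{HT2}; see also \cite{HT}, Chapter 7]\label{thm-HT}
For every real $t\ge1$ and every $\eta>0$,
\[
\sum_{n\le x}\Delta(n)^t\ll_{t,\eta}x(\log x)^{2^t-t-1+\eta}\qquad(x\ge2).
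\]
\end{theorem}

Every divisor of $dn$ is the product of a divisor of $d$ and a divisor of $n$. Hence $\Delta(dn)\le\tau(d)\Delta(n)$, and $\Delta^t\in\F$ for $1\le t\le2$.

We also use
\[
\omega_2(n)=\sum_{p^j\| n}\min(j,2),
\]
which satisfies
\begin{align}\label{omega2}
\omega(a)+\omega(b)\le\omega_2(ab)\le\omega_2(a)+\omega_2(b).
\end{align}
Since $2^{\omega_2(d)}\le\tau(d)^2$, we have $z^{\omega_2}\in\F$ for $1\le z\le2$. Clearly $\beta^{\omega}\in\F$ for $0<\beta<1$. Bounding by Euler products gives
\begin{align}\label{euler}
\sum_{n\le x}\frac{z^{\omega_2(n)}}{n}\ll(\log x)^z,\qquad \sum_{n\le x}\frac{\beta^{\omega(n)}}{n}\ll(\log x)^\beta .
\end{align}
Put $Q(\beta)=\beta\log\beta-\beta+1$. Theorem \ref{thm-NT} with $k=1$ yields the classical estimate
\begin{align}\label{few-primes}
\#\{a\le2N:\ \omega(a)\le\beta L\}\le\beta^{-\beta L}\sum_{a\le 2N}\beta^{\omega(a)}\ll N\ell^{-Q(\beta)}\qquad(0<\beta<1).
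\end{align}

\subsection{Lattice Points in a Rectangle}

\begin{lemma}\label{lem-lattice}
Let $\Lambda\subset\R^2$ be a lattice of covolume $1$, and let $C$ be a closed rectangle centred at the origin. If $\#(\Lambda\cap C)>3\operatorname{area}(C)$, then $\Lambda\cap C$ lies on a line through the origin.
\end{lemma}

\begin{proof}
Otherwise $\Lambda\cap C$ contains $\pm v_1,\pm v_2$ with $v_1,v_2$ linearly independent, so its convex hull has area $A\ge2$. Pick's formula then gives $\#(\Lambda\cap C)\le2A+2\le3A\le3\operatorname{area}(C)$.
\end{proof}

\section{Divisor Sums over Bohr Sets}\label{sec-bohr}

For $X>0$ and $0<h<\frac12$ define
\[
\B(X,h)=\{m\in\N:\ m\le X,\ \|\alpha m\|\le h,\ r(m)\ne0\}.
\]
The labels of the short non-resonant gaps lie in $\B(N^2,K/N)$. Because the resonant integers have been removed, the next result needs no Diophantine hypothesis. Passing to congruences modulo $q$ is a standard step in the study of $\alpha n^2$; see \cite{RSZ,HB}.

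\begin{prop}\label{prop-bohr}
Let $X>0$ and $0<h<\frac12$.
\begin{itemize}
\item[(i)] We have $\#\B(X,h)\ll Xh+N^{3/2}h+N^{-3/2}X$.
\item[(ii)] If $N^{7/4}\le X\le4N^2$, $h\ge N^{-5/4}$ and $F\in\F$, then
\[
\sum_{m\in\B(X,h)}F(m)\ll\frac{XhL^5}{\ell}\sum_{n\le4N^2}\frac{F(n)}{n}.
\]
\end{itemize}
\end{prop}

\begin{proof}
Set
\[
H=qh+|\theta|X,\qquad Y=\min\Big(X,\frac{2qh}{|\theta|}\Big),
\]
so that $HY\le3qXh$. Let $m\in\B(X,h)$ and $r=r(m)$. By \eqref{r-identity} we have $|r+\theta m|\le qh$, and therefore $0<|r|\le H$. For a given $r$, the integer $m$ satisfies $um\equiv r\pmod q$ and lies in an interval $J_r\subset[0,X]$ of length $Y$. Thus $\#\B(X,h)\le2H(Y/q+1)$, and (i) follows from \eqref{dirichlet}.

Under the hypotheses of (ii), \eqref{dirichlet} gives $Y/q\ge N^{1/4}$. Fix $r$ and let $d=\gcd(r,q)$. Since $\gcd(u,q)=1$, we can write $m=dm'$, where $m'$ belongs to a fixed reduced class modulo $q/d$. Moreover $m'$ lies in a subinterval of $[0,4N^2]$ of length
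\[
Y/d\ge(q/d)N^{1/4}\ge(q/d)(4N^2)^{1/10}.
\]
We apply \eqref{class} and Theorem \ref{thm-NT}, together with the bound $k/\varphi(k)\ll L$ for $k\le N^{3/2}$. The contribution of this value of $r$ is
\[
\ll\tau(d)^2\,\frac{YL}{q\ell}\sum_{n\le4N^2}\frac{F(n)}{n}.
\]
It remains to sum over $r$. We have
\[
\sum_{0<|r|\le H}\tau(\gcd(r,q))^2\le2H\sum_{d\mid q}\frac{\tau(d)^2}{d}\ll H\Big(\frac{q}{\varphi(q)}\Big)^4\ll HL^4,
\]
and (ii) follows from $HY\le3qXh$.
\end{proof}

Inserting \eqref{euler}, or Theorem \ref{thm-HT} after partial summation, we obtain the two cases that we shall use.

\begin{cor}\label{cor-bohr}
Fix $z,t\in[1,2]$. For $N^{7/4}\le X\le4N^2$ and $N^{-5/4}\le h<\frac12$,
\begin{align}
\sum_{m\in\B(X,h)}z^{\omega_2(m)}&\ll Xh\,\ell^{\,z-1+o(1)},\label{bohr-omega}\\
\sum_{m\in\B(X,h)}\Delta(m)^t&\ll Xh\,\ell^{\,2^t-t-1+o(1)}.\label{bohr-Delta}
\end{align}
\end{cor}

\section{Gaps with a Factor in a Thin Set}\label{sec-thin}

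For a fixed $a$, the condition that $\|\alpha ab\|$ be small is a lattice point problem in $b$. This point of view is used for the pair correlation in \cite{MS} and \cite{HB}, where one must likewise bound the number of $a$ whose lattice has a very short vector. We obtain the bound we need from \eqref{bohr-Delta} with $t=1$.

\begin{prop}\label{prop-thin}
Let $1\le K\le\ell$ and $\ell^{-1}\le\rho\le K^{-1}$. Let $\A$ be a set of $O(\rho N)$ integers in $[1,2N]$. Then the number of short non-resonant gaps having at least one factor in $\A$ is
\[
\ll N(K\rho)^{1/2}\ell^{o(1)}.
\]
\end{prop}

\begin{proof}
For $1\le a\le2N$ let
\[
W(a)=\#\{1\le b\le2N:\ ab\in\B(4N^2,K/N)\}.
\]
The condition on $(a,b)$ is symmetric, so it suffices to bound $\sum_{a\in\A}W(a)$. Put $R_0=13(K/\rho)^{1/2}$, and note that $R_0\ge13K$. The $a\in\A$ with $W(a)<R_0$ contribute $O(\rho NR_0)$, which is acceptable.

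Suppose that $W(a)\ge R\ge R_0$. The lattice $\{(b,a\alpha b-c):b,c\in\Z\}$ has covolume $1$. It has at least $2W(a)>24K$ points in the rectangle $[-2N,2N]\times[-K/N,K/N]$, whose area is $8K$. By Lemma \ref{lem-lattice}, the lattice points in this rectangle are
\[
j\,(b_0,\,a\alpha b_0-c_0),\qquad|j|\le J,
\]
for some integers $b_0\ge1$, $c_0$ and $J\ge W(a)\ge R$. For $1\le j\le J$ we have $c(jab_0)=jc_0$, and hence $r(jab_0)=jr(ab_0)$. Since $W(a)>0$, it follows that $r(ab_0)\neq0$. Therefore
\begin{align}\label{short-vector}
b_0\le\frac{2N}{R},\qquad ab_0\in\B(X,h),\qquad\text{where}\quad X=\frac{4N^2}{R},\quad h=\frac{K}{NR}.
\end{align}
Let $V(R)$ be the number of pairs $(a,b_0)$ with $a\le2N$ that satisfy \eqref{short-vector}. We have shown that at most $V(R)$ values of $a$ have $W(a)\ge R$.

First let $R\le N^{1/5}$. Given $m=ab_0$, the divisor $a$ lies in the interval $[2Nm/X,2N]$. If $m>X/\ell$, this leaves $O(L\Delta(m))$ choices for $a$. If $m\le X/\ell$, there are at most $\tau(m)\ll\ell\Delta(m)$ choices. By \eqref{bohr-Delta} with $t=1$,
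\[
V(R)\ll L\sum_{m\in\B(X,h)}\Delta(m)+\ell\sum_{m\in\B(X/\ell,h)}\Delta(m)\ll\frac{KN}{R^2}\,\ell^{o(1)}.
\]
For $R>N^{1/5}$, the divisor bound and Proposition \ref{prop-bohr}(i) give
\[
V(R)\ll N^{o(1)}\Big(\frac{KN}{R^2}+\frac{KN^{1/2}}{R}\Big)\ll\frac{N^{4/5+o(1)}}{R}.
\]
Summing over $R=2^iR_0\le2N$ with $i\ge0$, we obtain
\[
\sum_{a:\,W(a)\ge R_0}W(a)\le\sum_R2R\,V(R)\ll\frac{KN}{R_0}\,\ell^{o(1)}+N^{4/5+o(1)}\ll N(K\rho)^{1/2}\ell^{o(1)}.\qedhere
\]
\end{proof}

\section{The Main Theorems}\label{sec-main}

\subsection{The Number of Different Lengths}

We separate the labels according to their number of prime factors, as Erd\H{o}s did for the multiplication table \cite{Erdos}.

\begin{theorem}\label{thm-uniform}
For every irrational $\alpha$ and every $q$ as in \eqref{dirichlet},
\[
T_\alpha(N)\ll\frac{N}{(\log N)^{1/50}}+\frac{N}{(q^2\|q\alpha\|)^{1/4}},
\]
with an absolute implied constant.
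\end{theorem}

\begin{proof}
Recall \eqref{D}. If $D<1$ there is nothing to prove. Otherwise take $K=\min(\ell^{1/50},D^{1/4})$. By \eqref{long} and Lemma \ref{lem-resonant}, the long gaps and the short resonant gaps together have at most
\[
N/K+N(K/D)^{1/3}\le2N/K
\]
different lengths, which is acceptable.

Let $\A=\{a\le2N:\ \omega(a)\le\frac23L\}$. Since $Q(\frac23)=0.06302\ldots$, the bound \eqref{few-primes} allows us to apply Proposition \ref{prop-thin} with $\rho=\ell^{-0.063}$. The number of short non-resonant gaps with a factor in $\A$ is thus
\[
\ll N\ell^{(0.02-0.063)/2+o(1)}\ll N\ell^{-1/50}.
\]
By \eqref{omega2}, every remaining gap has a label $m\in\B(N^2,K/N)$ with $\omega_2(m)>\frac43L$. By \eqref{bohr-omega} with $z=\frac43$, the number of such labels is at most
\[
z^{-zL}\sum_{m\in\B(N^2,K/N)}z^{\omega_2(m)}\ll KN\ell^{-Q(4/3)+o(1)}\ll N\ell^{-1/50},
\]
because $Q(\frac43)=0.05024\ldots$. Each label accounts for a single length.
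\end{proof}

For fixed irrational $\alpha$, \eqref{dirichlet} forces $q\to\infty$ as $N\to\infty$. Hence Theorem \ref{thm-uniform} implies Theorem \ref{thm-T}(i). Together with Lemma \ref{lem-resonant}, it also gives the upper bound in \eqref{T-bounds}.

\subsection{The Multiplicity of a Typical Gap}

\begin{proof}[Proof of Theorem \ref{thm-mult}]
Take $K=\ell^{\eps^2/100}$. Implied constants may now depend on $\alpha$ and $\eps$, and we call a set of gaps \emph{negligible} if it has $O(N/K)$ elements. By \eqref{long} and Lemma \ref{lem-resonant}, the long gaps and the short resonant gaps are negligible. From now on we consider only short non-resonant gaps, and we write $\B=\B(N^2,K/N)$.

\medskip
\emph{The lower bound.} Let $\xi=\eps/4$ and $\A=\{a\le2N:\ \omega(a)\le(1-\xi)L\}$. Since $Q(1-\xi)\ge\xi^2/2$, we may apply Proposition \ref{prop-thin} with $\rho=\ell^{-\eps^2/32}$. As $\frac12(\frac1{32}-\frac1{100})>\frac1{100}$, the gaps with a factor in $\A$ are negligible. By \eqref{omega2}, all the other gaps have labels in
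\[
\mathcal M=\{m\in\B:\ \omega_2(m)>2(1-\xi)L\}.
\]
By \eqref{bohr-omega} with $z=2$,
\[
\#\mathcal M\le2^{-2(1-\xi)L}\sum_{m\in\B}2^{\omega_2(m)}\ll KN\ell^{-\kappa+\xi\log4+o(1)}.
\]
The number of gaps with label in $\mathcal M$ and multiplicity less than $\ell^{\kappa-\eps}$ is therefore at most
\[
\ell^{\kappa-\eps}\,\#\mathcal M\ll KN\ell^{-\eps/2}\ll N/K.
\]

\medskip
\emph{The upper bound.} For $m\in\B$, let $\nu(m)$ be the number of short gaps with label $m$. This is the multiplicity of each of those gaps. Using $\nu(m)\le\tau(m)\ll\ell\Delta(m)$ and \eqref{bohr-Delta} with $t=1$, we see that the gaps with $m\le N^2/\ell^2$ number
\[
\ll\ell\sum_{m\in\B(N^2/\ell^2,\,K/N)}\Delta(m)\ll KN\ell^{-1+o(1)},
\]
so they are negligible.

If $m>N^2/\ell^2$, then both factors of a gap with label $m$ lie in $[N/(2\ell^2),2N]$. Hence $\nu(m)\ll L\Delta(m)$. Let $\lambda=\eps/2$. By \eqref{bohr-Delta} with $t=1+\lambda$, the number of gaps with $m>N^2/\ell^2$ and multiplicity greater than $\ell^{\kappa+\eps}$ is at most
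\[
\ell^{-\lambda(\kappa+\eps)}\sum_{\substack{m\in\B\\ m>N^2/\ell^2}}\nu(m)^{1+\lambda}\ll KN\,\ell^{\,2^{1+\lambda}-2-\lambda-\lambda(\kappa+\eps)+o(1)}.
\]
The function $\lambda\mapsto2^{1+\lambda}-2-\lambda$ vanishes at $0$ and has derivative $\kappa$ there. Its second derivative is at most $4(\log2)^2<2$ on $[0,1]$. It is therefore at most $\kappa\lambda+\lambda^2$ on that interval, and the last bound is
\[
\ll KN\ell^{-\eps^2/4+o(1)}\ll N/K.\qedhere
\]
\end{proof}

For large $N$, at least $N/2$ gaps have multiplicity at most $\ell^{\kappa+\eps}$. Since $T_\alpha(N)=\sum_I1/\nu(I)$, this gives the lower bound in \eqref{T-bounds}.

\subsection{Random Values of $\alpha$}

In this subsection $\PP$ and $\E$ refer to Lebesgue measure for $\alpha\in[0,1]$. Let
\[
\mathcal D=\{n'^2-n^2:\ 1\le n<n'\le N\},\qquad M=\#\mathcal D.
\]
Ford \cite[Corollary 3]{Ford} proved that the number of different products $ab$ with $1\le a,b\le x$ has order $x^2(\log x)^{-\delta}(\log\log x)^{-3/2}$. Every element of $\mathcal D$ is a product of two integers not exceeding $2N$. Conversely, $\mathcal D$ contains $4ab=(a+b)^2-(b-a)^2$ whenever $1\le a<b\le N/2$. Hence, as in \cite{AEM},
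\begin{align}\label{M}
M\asymp N\Phi(N).
\end{align}

We need two lemmas. The first is a standard overlap estimate.

\begin{lemma}\label{lem-overlap}
For $m,m'\in\N$ and $0<h<\frac12$,
\[
\PP\big(\|\alpha m\|<h,\ \|\alpha m'\|<h\big)\le4h^2+2h\,\frac{\gcd(m,m')}{\max(m,m')}.
\]
\end{lemma}

\begin{proof}
Multiplication by a positive integer preserves Lebesgue measure on $\R/\Z$. We may therefore assume that $\gcd(m,m')=1$, and also that $m\ge m'$. The first condition says that $\alpha=(j+w)/m$ with $j$ taken modulo $m$ and $|w|<h$. For fixed $w$, the $m$ points $m'(j+w)/m$ are equally spaced modulo $1$. At most $2hm+1$ of them satisfy the second condition, so the probability is at most $(2h/m)(2hm+1)$.
\end{proof}

\begin{lemma}\label{lem-gcd}
For distinct $n,n',k\in\{1,\dots,N\}$ write $m=|n'^2-n^2|$ and $m'=|k^2-n^2|$. Then, summing over all such triples,
\[
\sum_{n,n',k}\frac{\gcd(m,m')}{\max(m,m')}\ll N^{3/2+o(1)}.
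\]
\end{lemma}

\begin{proof}
By symmetry we may assume that $m'\le m$. Write $m=gv$ and $m'=gw$ with $g=\gcd(m,m')$, so that the summand is $1/v$.

Suppose first that $v\le N^{1/2}$. For one choice of sign we have
\[
wn'^2\mp vk^2=(w\mp v)n^2.
\]
The right-hand side is nonzero, since otherwise $k=n'$. For nonzero integers $A,B,C$, the equation $Ax^2+By^2=C$ has $O_\eta\big((|ABC|N)^\eta\big)$ solutions with $1\le x,y\le N$; see \cite[Lemma 3.5]{VW}. Thus $n,v,w$ determine $(n',k)$ up to $N^{o(1)}$ possibilities. These triples contribute at most
\[
N^{1+o(1)}\sum_{v\le N^{1/2}}\sum_{w\le v}\frac1v\ll N^{3/2+o(1)}.
\]

Now suppose that $v>N^{1/2}$. Fix $n$, $n'$ and the divisor $g$ of $m$. Since $g\mid(k-n)(k+n)$, there is a factorization $g=g_1g_2$ with $g_1\mid k-n$ and $g_2\mid k+n$. This confines $k$ to one class modulo $g/f$, where $f=\gcd(g_1,g_2)$. We have $f\mid2n$ and $f^2\mid m$, so $f\mid2n'$ and $f\le2\gcd(n,n')$. Hence there are at most $\tau(g)\big(2N\gcd(n,n')/g+1\big)$ values of $k$, each with summand $g/m<N^{-1/2}$. These triples contribute at most
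\[
N^{o(1)}\sum_{n\ne n'}\Big(\frac{N\gcd(n,n')}{|n'^2-n^2|}+N^{-1/2}\Big)\ll N^{3/2+o(1)}.
\]
In the last step we used
\[
\sum_{n\ne n'}\frac{\gcd(n,n')}{|n'^2-n^2|}\ll\sum_{d\le N}\frac1d\sum_{a,b\le2N}\frac1{ab}\ll\ell^3.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-random}]
\emph{The lower bounds.} Let $s_N=\max(\psi(N)^{-1/2},\ell^{-1})$, which tends to $0$, and let $h=s_N/N$. Put
\[
U=\#\{m\in\mathcal D:\ \|\alpha m\|<h\}.
\]
Then $\E U=2hM$. By Lemma \ref{lem-overlap} and the bound $\sum_{m'\le m}\gcd(m,m')\le m\tau(m)$,
\[
\operatorname{Var}U\le2h\sum_{m,m'\le N^2}\frac{\gcd(m,m')}{\max(m,m')}\ll hN^2\ell.
\]
This is $o(h^2M^2)$ by \eqref{M}. Hence $U\ge hM$ with probability tending to $1$.

For each $m\in\mathcal D$ fix one representation $m=n'^2-n^2$. Call $m$ \emph{blocked} if $\|\alpha m\|<h$ and $\|\alpha(k^2-n^2)\|<h$ for some $k\le N$ other than $n$ and $n'$. Let $U'$ be the number of blocked $m$. Lemmas \ref{lem-overlap} and \ref{lem-gcd} give
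\[
\E U'\ll h^2NM+hN^{3/2+o(1)}\ll s_N\,hM.
\]
So $U'\le hM/2$ with probability tending to $1$.

If $\|\alpha m\|<h$ and $m$ is not blocked, then the shorter arc between $x_n$ and $x_{n'}$ is a gap of length $\|\alpha m\|$. For irrational $\alpha$ these lengths are all different. With probability tending to $1$ we therefore have
\[
T_\alpha(N)\ge T_\alpha(N;s)\ge U-U'\ge\tfrac12hM\gg s_N\Phi(N).
\]
Since $s_N\psi(N)\to\infty$, both lower bounds follow.

\medskip
\emph{The upper bounds.} For $0<S<N/2$, every gap length not exceeding $S/N$ equals $\|\alpha m\|$ for some $m\in\mathcal D$. Hence
\begin{align}\label{first-moment}
\E\,T_\alpha(N;S)\le2SM/N\ll S\,\Phi(N).
\end{align}
Markov's inequality now completes the proof of (i).

For (ii), let $\gamma$ be uniform on $\R/\Z$ and independent of $\alpha$. The points $\alpha n^2-\gamma$ are uniform and pairwise independent. The number of them in $[0,S/(2N))$ has mean $S/2$ and variance at most $S/2$, so it vanishes with probability at most $2/S$. For fixed $\alpha$, each gap longer than $S/N$ provides a set of $\gamma$ of measure at least $S/(2N)$ on which this number vanishes, and these sets are disjoint. The expected number of such gaps is thus at most $4N/S^2$. Together with \eqref{first-moment}, this gives
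\[
\E\,T_\alpha(N)\ll S\,\Phi(N)+N/S^2.
\]
We take $S=(N/\Phi(N))^{1/3}$ and apply Markov's inequality.
\end{proof}

\section{Some Exceptional Values of $\alpha$}\label{sec-examples}

We finish by showing that the second term in Theorem \ref{thm-uniform} cannot be omitted. The prime $d$ below is arbitrary, so the obstruction can occur at any fixed size of $q^2\|q\alpha\|$.

\begin{prop}\label{prop-exception}
Let $5\le d<p$ be primes, let $q=dp$, and let $\gcd(u,q)=1$. If $\alpha$ is irrational and $q^2|q\alpha-u|<d^2/4$, then for $N=2p$ we have
\[
T_\alpha(N)\ge\frac{N}{2d}-1.
\]
\end{prop}

\begin{proof}
Write $\alpha=u/q+\zeta$. The numbers $\zeta n^2$, $1\le n\le N$, all have the same sign and have absolute value less than $1/q$. Hence the points $x_n$ fall into disjoint arcs according to the class of $n^2$ modulo $q$. Within each arc they are ordered monotonically in $n$.

Let $1\le n<p$ with $2n+p\equiv0\pmod d$. There are at least $p/d-1$ such $n$, and each satisfies $(n+p)^2\equiv n^2\pmod q$. Suppose that $n<k<n+p$ and $k^2\equiv n^2\pmod q$. Reducing modulo $p$ shows that $k=p-n$ or $k=2p-n$. Modulo $d$ we then have $k\equiv-3n$ or $k\equiv-5n$, so $d$ divides $8n^2$ or $24n^2$. It follows that $d\mid n$, and hence $d\mid p$, which is false.

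Therefore $x_n$ and $x_{n+p}$ are the endpoints of a gap of length $|\zeta|\,p\,(2n+p)$. These lengths are different for different $n$.
\end{proof}

\begin{proof}[Proof of the last assertion of Theorem \ref{thm-T}]
For $\sigma>0$, let $E_\sigma$ be the set of $\alpha\in[0,1]$ such that $|\alpha-u/q|<q^{-\sigma}$ for infinitely many reduced fractions $u/q$ with $q=5p$ and $p>5$ prime. By Proposition \ref{prop-exception}, every irrational $\alpha\in E_3$ has $\limsup T_\alpha(N)/N\ge\frac1{10}$. It also has $\mu(\alpha)\ge3$.

For these denominators we have $\sum1/q=\infty$ and $\varphi(q)\ge q/2$. By the theorem of Duffin--Schaeffer \cite[Theorem I]{DS}, these two properties imply that $E_2$ has full Lebesgue measure.

We now use the mass transference principle of Beresnevich--Velani \cite{BV}. It states that if $0<t<1$, $r_i\to0$, and almost every point of $[0,1]$ lies in infinitely many of the intervals $(y_i-r_i^t,y_i+r_i^t)$, then the points lying in infinitely many of the intervals $(y_i-r_i,y_i+r_i)$ form a set of infinite $t$-dimensional Hausdorff measure. With $t=\frac23$, this shows that $E_3$ has infinite $\frac23$-dimensional measure.

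For each $j\in\N$, the set $\{\alpha\in[0,1]:\mu(\alpha)>3+1/j\}$ has $\frac23$-dimensional measure zero, because $\sum_qq^{1-\frac23(3+1/j)}$ converges. The rationals also have measure zero. Hence $E_3$ contains irrationals with $\mu(\alpha)=3$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AEM} C. Aistleitner, D. El-Baz and M. Munsch, Difference sets and the metric theory of small gaps, arXiv:2108.02227.

\bibitem{ALLM} C. Aistleitner, T. Lachmann, P. Leonetti and P. Minelli, On the number of gaps of sequences with Poissonian pair correlations, arXiv:1908.06292.

\bibitem{BGS} A. Balog, A. Granville and J. Solymosi, Gaps between fractional parts, and additive combinatorics, arXiv:1410.8404.

\bibitem{BV} V. Beresnevich and S. Velani, A mass transference principle and the Duffin--Schaeffer conjecture for Hausdorff measures, \emph{Ann. of Math.} 164 (2006), 971--992.

\bibitem{BBRR} V. Blomer, J. Bourgain, M. Radziwi\l\l\ and Z. Rudnick, Small gaps in the spectrum of the rectangular billiard, arXiv:1604.02413.

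\bibitem{Drobot} V. Drobot, Gaps in the sequence $n^2\vartheta \pmod 1$, \emph{Internat. J. Math. Math. Sci.} 10 (1987), 131--134.

\bibitem{DS} R. J. Duffin and A. C. Schaeffer, Khintchine's problem in metric Diophantine approximation, \emph{Duke Math. J.} 8 (1941), 243--255.

\bibitem{Erdos} P. Erd\H{o}s, An asymptotic inequality in the theory of numbers (in Russian), \emph{Vestnik Leningrad. Univ.} 15 (1960), 41--49.

\bibitem{Ford} K. Ford, The distribution of integers with a divisor in a given interval, \emph{Ann. of Math.} 168 (2008), 367--433.

\bibitem{HT2} R. R. Hall and G. Tenenbaum, The average orders of Hooley's $\Delta_r$-functions, II, \emph{Compositio Math.} 60 (1986), 163--186.

\bibitem{HT} R. R. Hall and G. Tenenbaum, \emph{Divisors}, Cambridge Tracts in Mathematics 90, Cambridge University Press, 1988.

\bibitem{HB} D. R. Heath-Brown, Pair correlation for fractional parts of $\alpha n^2$, \emph{Math. Proc. Cambridge Philos. Soc.} 148 (2010), 385--407.

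\bibitem{LS} G. Larcher and W. Stockinger, Some negative results related to Poissonian pair correlation problems, arXiv:1803.05236.

\bibitem{MS} J. Marklof and A. Str\"ombergsson, Equidistribution of Kronecker sequences along closed horocycles, \emph{Geom. Funct. Anal.} 13 (2003), 1239--1280.

\bibitem{NT} M. Nair and G. Tenenbaum, Short sums of certain arithmetic functions, \emph{Acta Math.} 180 (1998), 119--144.

\bibitem{Reg} S. Regavim, Minimal gaps and additive energy in real-valued sequences, arXiv:2106.04261.

\bibitem{RS} Z. Rudnick and P. Sarnak, The pair correlation function of fractional parts of polynomials, \emph{Comm. Math. Phys.} 194 (1998), 61--70.

\bibitem{RSZ} Z. Rudnick, P. Sarnak and A. Zaharescu, The distribution of spacings between the fractional parts of $n^2\alpha$, \emph{Invent. Math.} 145 (2001), 37--57.

\bibitem{Shiu} P. Shiu, A Brun--Titchmarsh theorem for multiplicative functions, \emph{J. Reine Angew. Math.} 313 (1980), 161--170.

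\bibitem{Sos} V. T. S\'os, On the distribution mod 1 of the sequence $n\alpha$, \emph{Ann. Univ. Sci. Budapest. E\"otv\"os Sect. Math.} 1 (1958), 127--134.

\bibitem{Suranyi} J. Sur\'anyi, \"Uber die Anordnung der Vielfachen einer reellen Zahl mod 1, \emph{Ann. Univ. Sci. Budapest. E\"otv\"os Sect. Math.} 1 (1958), 107--111.

\bibitem{Swi} S. \'Swierczkowski, On successive settings of an arc on the circumference of a circle, \emph{Fund. Math.} 46 (1958), 187--189.

\bibitem{VZ} M. V\^aj\^aitu and A. Zaharescu, Distinct gaps between fractional parts of sequences, \emph{Proc. Amer. Math. Soc.} 130 (2002), 3447--3452.

\bibitem{VW} R. C. Vaughan and T. D. Wooley, Further improvements in Waring's problem, \emph{Acta Math.} 174 (1995), 147--240.

\end{thebibliography}

\end{document}
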